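\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand\e{\epsilon}
\newcommand\R{{\mathbb R}}
\newcommand\Sc{\operatorname{Scal}}
\newcommand\Ric{\operatorname{Ric}}

\begin{document}
\title{Optimal Sobolev inequalities of higher order on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Best constant, Aubin's conjecture, higher order Sobolev inequality, Lane--Emden system.}

\begin{abstract}
On a closed Riemannian manifold $M$ of dimension $n$, consider the inequality
$$
\|u\|_q^\theta\le K^\theta\|D^ku\|_p^\theta+B\|u\|_r^\theta,\qquad q=\frac{np}{n-kp},
$$
where $D^k$ is $\Delta^{k/2}$ or $\nabla\Delta^{(k-1)/2}$ and $K$ is the Euclidean best constant. The admissibility of $K$ has been established for $k=1$ (Aubin's conjecture) and for $p=2$. We prove the analogue of Aubin's conjecture for every $k$ and every $1<p<n/k$. We also find the supremum of the exponents $\theta\le p$ for which the inequality holds on every $M$. For example, when $k=2$, $n\ge5$ and $\theta=r=p$, it holds on every $M$ if and only if $p\le 1+2/n$ or $p>(n+2)/4$.
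\smallskip

\noindent{\sc R\'esum\'e.} Sur une vari\'et\'e riemannienne ferm\'ee, nous \'etudions l'in\'egalit\'e de Sobolev d'ordre $k$ avec la meilleure constante euclidienne. Nous d\'emontrons l'analogue de la conjecture d'Aubin pour tous $k$ et $p$, et nous d\'eterminons la borne sup\'erieure des exposants $\theta\le p$ admissibles.
\end{abstract}

\maketitle

\section{Introduction}
We consider the inequality
\begin{equation}\label{I}
\|u\|_q^\theta\le K^\theta\|D^ku\|_p^\theta+B\|u\|_r^\theta,\qquad u\in W^{k,p}(M),
\end{equation}
on a smooth closed Riemannian manifold $(M,g)$ of dimension $n\ge2$. Here $k\ge1$ is an integer,
$$
1<p<\frac nk,\qquad q=\frac{np}{n-kp},\qquad 1\le r<q,\qquad 0<\theta\le p,
$$
and $D^k=\Delta^m$ if $k=2m$, $D^k=\nabla\Delta^m$ if $k=2m+1$. The number $K$ is the best constant in $\|u\|_q\le K\|D^ku\|_p$ for $u\in C_c^\infty(\R^n)$. We say that \eqref{I} \emph{holds} if it is true with some $B$ independent of $u$. This property becomes stronger as $\theta$ increases. It is standard that $K$ can be replaced by any larger constant and by no smaller one. The question is whether $K$ itself is admissible.

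For $k=1$ and $r=p$, Aubin \cite{A} conjectured that \eqref{I} holds with $\theta=p$ if $p\le2$, and with $\theta=p/(p-1)$ if $p>2$. Hebey and Vaugon \cite{HV} proved this for $p=2$. Druet \cite{D2} and Aubin and Li \cite{AL} proved it for all $p$, with $\theta=\min\{p,2\}$. For $p>2$, positive scalar curvature can rule out $\theta=p$, see \cite{D1}. Other remainders were studied in \cite{AL,DHV}, and \cite{DH} surveys the first order theory.

For $k\ge2$, the inequality
\begin{equation}\label{IW}
\|u\|_q^\theta\le K^\theta\|D^ku\|_p^\theta+B\|u\|_{W^{k-1,p}}^\theta
\end{equation}
is known when $\theta=p=2$. After work of Djadli, Hebey and Ledoux \cite{DHL}, it was proved by Hebey \cite{H} for $k=2$, and by Carletti \cite{C} and Zeitler \cite{Z} for all $k$. Biezuner and Montenegro \cite{BM} studied $k=2$ for general $p$. They obtained the inequality with $K+\varepsilon$ in place of $K$, and showed that positive scalar curvature can rule out \eqref{I} when $\theta=r=p=2$. To our knowledge, for $k\ge2$ and $p\ne2$ it has remained open whether $K$ is admissible on every closed manifold. The blow-up theory for $p=2$, see \cite{C,CP}, uses a linear principal part and explicit extremals. Neither is available for general $p$.

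Our main tool comes from a paper of Guerra \cite{G} on a different question. For $k=2$ the Euclidean extremals solve the critical Lane--Emden system
$$
-\Delta u=v^{1/(p-1)},\qquad -\Delta v=u^{q-1}.
$$
Guerra found the blow-up rates of least energy solutions of the nearly critical system in convex domains; see \cite{CK} for extensions. His main step bounds the concentrating solution everywhere by a multiple of the ground state. It needs no formula for the ground state: outside the core of the bubble the critical terms have small norm, and they can be absorbed. The bound reflects the two decay regimes of \cite{HvV}, in which the far field of $u$ is either a Green's function or the potential of a power of one. We prove a bound of this kind in every order, for functions that solve no equation and are only almost extremal.

Our first result is the higher order form of Aubin's conjecture.

\begin{theorem}\label{t1}
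For every $M$, $k$ and $p$ as above, \eqref{IW} holds with $\theta=\min\{p,2\}$.
\end{theorem}

It follows from a sharp result on \eqref{I}. Write $p'=p/(p-1)$ and
$$
a=\frac nq,\qquad d=\frac nr-\frac nq,\qquad
b=\begin{cases} n/p' & \text{if $k$ is even},\\ n/p'+1&\text{if $k\ge3$ is odd},\\ \infty&\text{if } k=1.\end{cases}
$$
Put $\tau=\min\{ap',bp\}$, $\sigma=\min\{\tau,dp\}$ and
$$
\theta_*=p\quad\text{if }\sigma\le2,\qquad
\theta_*=\frac{2p\sigma}{2\sigma+dp(\sigma-2)}\quad\text{if }\sigma>2 .
$$
For $k=2$, the cases $bp<ap'$ and $bp>ap'$ are the two regimes of \cite{G}. Confining a bubble of size $\e$ to a ball of radius $\rho$ costs about $(\e/\rho)^\tau$, while positive curvature gains about $\e^2$. The next theorem expresses the balance between the two.

\begin{theorem}\label{t2}
Let $M$, $k$, $p$ and $r$ be as above.

a) Inequality \eqref{I} holds for every $\theta<\theta_*$. It also holds for $\theta=\theta_*$, except possibly when $\sigma=ap'=2$.

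b) Assume that the scalar curvature is positive somewhere. Then \eqref{I} fails for $\theta_*<\theta\le p$. If $\sigma=ap'=2<dp$, it fails for $\theta=\theta_*=p$.

c) If the scalar curvature is negative everywhere, or if $M$ is flat, then \eqref{I} holds with $\theta=p$.
\end{theorem}

For the classical choice $\theta=r=p$, set
$$
p_+=\frac{n+2}{k+2},\qquad p_-=\frac{n+2}{n}\ \ (k\text{ even}),\qquad p_-=\frac{n+2}{n+1}\ \ (k\text{ odd}).
$$

\begin{theorem}\label{t3}
Let $k\ge2$. If $p_-<p\le p_+$ or $p_-=p=p_+$, then
$$
\|u\|_q^p\le K^p\|D^ku\|_p^p+B\|u\|_p^p
$$
fails on every closed manifold whose scalar curvature is positive somewhere. For all other $p\in(1,n/k)$ it holds on every closed manifold.
\end{theorem}

In particular, take $k=2$. On manifolds with positive scalar curvature somewhere, the last inequality never fails if $n=3$, fails only for $p=3/2$ if $n=4$, and fails exactly for $1+2/n<p\le(n+2)/4$ if $n\ge5$. By Theorem \ref{t2}, the inequality $\|u\|_q\le K\|\Delta u\|_p+B\|u\|_p$ always holds, and its exponent $\theta=1$ is optimal when $n/(n-2)\le p\le\sqrt{n/2}$.

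\begin{remark}
Parts a) and b) of Theorem \ref{t2} leave one endpoint undecided, namely $\theta=p$ when $\sigma=ap'=dp=2$. This forces $p=p_+$ and $r=n/2$. In Theorem \ref{t1} it occurs only for $p=2$ and $n=2k+2$, and there we quote \cite{HV,H,C}. For $k=1$, and for $k=p=2$, parts of Theorem \ref{t2} are contained in the works cited above.
\end{remark}

Besides the idea of \cite{G}, we use Lions' compactness theorem \cite{L}, Talenti's comparison \cite{T} and Druet's local isoperimetric inequality \cite{D3}. The use of symmetrization in this subject goes back to \cite{A}, and the gain from a bounded support to \cite{BL}.

\section{Preliminaries}
We write $m=\lfloor k/2\rfloor$, and $D_0^k$ for the Euclidean version of $D^k$. When $k=1$ we replace $b$ by a finite number with $bp>ap'$, which does not change $\tau$. Set
$$
J(u)=\|u\|_q^p-K^p\|D^ku\|_p^p .
$$
Since $1-x^\theta$ and $1-x^p$ are comparable on $[0,1]$, \eqref{I} holds if and only if
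\begin{equation}\label{IJ}
J(u)\le B'\|u\|_r^\theta\quad\text{for all $u\in C^\infty(M)$ with }\|u\|_q=1,
\end{equation}
for some $B'$. Elliptic regularity and the Sobolev embedding give
\begin{equation}\label{ell}
\|u\|_q+\|u\|_{W^{k,p}}\le C(\|D^ku\|_p+\|u\|_1).
\end{equation}

We quote two results. The first is \cite[Theorem I.1 and Corollary I.2]{L}; for $k=1$ see also \cite{A}. Let $z_i\in C_c^\infty(\R^n)$ satisfy $\|z_i\|_q\to1$ and $\|D_0^kz_i\|_p\to1/K$. After translations, dilations $z\mapsto\e^az(\e\,\cdot)$ and a change of sign, a subsequence converges in $L^q(\R^n)$ to an extremal $u_*$. Moreover $(-\Delta)^ju_*$ is radial, nonnegative and nonincreasing for $0\le j\le m$.

The second is \cite[Theorem 1]{D3}. If $\Sc(x_0)<n(n-1)K_0$, then every smooth open set in a small ball around $x_0$ has at least the boundary area of a ball of equal volume in the space form of curvature $K_0$. Hence, for such sets $\Omega$ and Euclidean balls $B_s$,
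\begin{equation}\label{iso}
|\partial\Omega|\ge\frac{|\partial B_s|}{\beta(s)}\quad\text{if }|\Omega|=|B_s|,\qquad \beta(s)=1+C_0s^2 .
\end{equation}
We take $C_0=0$ if $\Sc(x_0)<0$ or $M$ is flat.

We use a volume preserving chart around $x_0$. In normal coordinates $y$ the volume density is $\Theta(y)=1-\frac16\Ric(y,y)+O(|y|^3)$. Put
$$
x=y\Big(n\int_0^1t^{n-1}\Theta(ty)\,dt\Big)^{1/n}=y\Big(1-\frac{\Ric(y,y)}{6(n+2)}+O(|y|^3)\Big).
$$
This map has Jacobian $\Theta$, so $dv_g=dx$ and $\Delta_g=\partial_i(g^{ij}\partial_j)$. We have $g^{ij}=\delta^{ij}+h^{ij}+O(|x|^3)$ with $h$ homogeneous of degree two. Computing $|\nabla|x||_g^2$ with the Gauss lemma gives
\begin{equation}\label{h}
h^{ij}\frac{x_ix_j}{|x|^2}=-\frac{\Ric(x,x)}{n+2}.
\end{equation}

Next we describe radial functions $u=u(s)$ on $\R^n$. Put $u^{[0]}=u$ and
$$
u^{[j]}=-(u^{[j-1]})'\ \ (j\text{ odd}),\qquad u^{[j]}=s^{1-n}(s^{n-1}u^{[j-1]})'\ \ (j\text{ even}).
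$$
Then $|u^{[k]}|=|D_0^ku|$. The functions $U_j(t)=e^{(a+j)t}u^{[j]}(e^t)$ satisfy $U_j=S_j^{-1}U_{j-1}$, where
$$
S_j^{-1}=a+j-1-\partial_t\ \ (j\text{ odd}),\qquad S_j^{-1}=n-a-j+\partial_t\ \ (j\text{ even}).
$$
Thus $S_j$ is the convolution with $e^{(a+j-1)t}1_{t<0}$ for odd $j$, and with $e^{-(n-a-j)t}1_{t>0}$ for even $j$. The exponents are $a,a+2,\dots$ in the first case and $b,b+2,\dots$ in the second. Therefore the kernel $\kappa$ of any nonempty product of distinct $S_j$ satisfies
\begin{equation}\label{ker}
0\le\kappa(t)\le C\min\{e^{at},e^{-bt}\}.
\end{equation}
We also note that if $G\ge0$ and $G(t)\ge ct^\alpha e^{-\gamma t}$ for $t\ge t_0\ge1$, then $S_jG$ and $S_j^*G$ satisfy a lower bound of the same form for $t\ge t_0+1$.

Norms and the pairing $\langle\cdot,\cdot\rangle$ on $\R$ are taken with respect to $|\mathbb S^{n-1}|\,dt$. Then $\|u\|_q=\|U_0\|_q$ and $\|D_0^ku\|_p=\|U_k\|_p$. The Euclidean inequality for radial functions gives, by density,
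$$
\|SF\|_q\le K\|F\|_p,\qquad S=S_1\cdots S_k .
$$
Given $F,H\ge0$ on $\R$, we shall always write
$$
U_j=S_{j+1}\cdots S_kF,\qquad V_j=S_j^*\cdots S_1^*H,\qquad X(t)=\int_{-\infty}^te^{-b(t-t')}F(t')\,dt',
$$
with $U_k=F$. Note that $\langle U_j,V_j\rangle=\langle H,SF\rangle$. Finally, let $\nu=\min\{ap',bq\}\ge\tau$ and
$$
\phi(t)=e^{-\tau t/p}\ \text{ if }ap'\ne bp,\qquad \phi(t)=(1+t)e^{-\tau t/p}\ \text{ if }ap'=bp .
$$
The following is our counterpart of the main lemma of \cite{G}.

\begin{lemma}\label{main}
There exist $\eta,C>0$ with the following property. Let $F,H\ge0$ satisfy
$$
\|F\|_p=\|H\|_{q'}=1,\qquad \|F\|_{L^p(0,\infty)}^p+\|H\|_{L^{q'}(0,\infty)}^{q'}\le\eta,
$$
and put $\delta=K-\langle H,SF\rangle$. Then for $t\ge0$,
\begin{align}
\|F\|_{L^p(t,\infty)}+\sum_{j=0}^{k-1}U_j(t)&\le C\big(X(t)+\delta^{1/p}+e^{-\nu t/p}\big),\label{mU}\\
X(t)&\le C\big(\delta^{1/p}+\phi(t)\big),\label{mX}\\
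\sum_{j=1}^kV_j(t)&\le C\big(\delta^{1/p'}+e^{-\nu t/p'}\big).\label{mV}
\end{align}
\end{lemma}
The proof is given in Section \ref{smain}. We now show that a sequence violating \eqref{IJ} forms one bubble.

\begin{lemma}\label{conc}
Let $u_i\in C^\infty(M)$ satisfy $\|u_i\|_q=1$, $J(u_i)>0$ and $\|u_i\|_r\to0$. Up to a subsequence and a sign, there are points $x_i\to x_0$, numbers $\e_i\to0$ and an extremal $u_*$ as above, with $\|u_*\|_q=1$, such that
$$
u_i-\e_i^{-a}u_*\big((\cdot-x_i)/\e_i\big)\to0
$$
in $L^q$ of the chart around $x_0$, and $u_i\to0$ in $L^q$ outside the chart. In particular
\begin{equation}\label{core}
\|u_i\|_r\ge c\,\e_i^d .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ell}, $u_i$ is bounded in $W^{k,p}$ and tends to $0$ in $W^{k-1,p}$. Let $\mu$ and $\mu'$ be weak limits of $|u_i|^qdv_g$ and $K^p|D^ku_i|^pdv_g$. Then $\mu'(M)\le1=\mu(M)$. Applying \eqref{ell} to $\psi u_i$ gives $\|\psi\|_{L^q(\mu)}\le C\|\psi\|_{L^p(\mu')}$ for smooth $\psi$, so $\mu$ is purely atomic by \cite[Lemma I.2]{L}.

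When the support of $\psi$ shrinks to a point $x$, the leading coefficients of $D^k$ approach those of $D_0^k$. The Euclidean inequality and \eqref{ell} then give $\mu(\{x\})^{p/q}\le\mu'(\{x\})$. Since $p<q$, both measures equal the unit mass at one point $x_0$.

By \eqref{ell}, $u_i\to0$ in $W^{k,p}$ away from $x_0$. So if $\psi$ is supported in the chart and equals $1$ near $x_0$, then $\|\psi u_i\|_q\to1$ and $\|D_0^k(\psi u_i)\|_p\to1/K$. Lions' theorem applies, and $\mu=\delta_{x_0}$ forces $x_i\to x_0$ and $\e_i\to0$. Rescaling the $L^r$ norm on $\{|x-x_i|<\e_i\}$ gives \eqref{core}.
\end{proof}

In the next two lemmas $B_\rho$ is a coordinate ball centred near $x_0$, with $\rho$ small. The constants do not depend on the ball.

\begin{lemma}\label{cut}
There exist $\eta_0,C>0$ and smooth functions $0\le\chi\le1$, compactly supported in $B_\rho$ and equal to $1$ on $B_{\rho/2}$, such that
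$$
J(u)\le J(\chi u)+C\rho^{-dp}\|u\|_r^p
$$
whenever $u\in C^\infty(M)$, $\|u\|_q=1$ and $\|u\|_{L^q(M\setminus B_{\rho/2})}\le\eta_0$.
\end{lemma}

\begin{proof}
Take a function with values in $[0,1]$, equal to $0$ on $B_{1/2}$ and to $1$ outside $B_{3/4}$, whose positive powers are all smooth. Let $\zeta$ be its rescaling to $B_\rho$, extended by $1$ to $M$. Put $\ell=d+n$ and $\chi=1-\zeta^{\ell p}$, and let
$$
N=\int_M\zeta^{\ell p}|D^ku|^p,\qquad Z=1_{B_\rho\cap\{\zeta>0\}}\sum_{j<k}(\rho\zeta)^{j-k}|\nabla^ju| .
$$
We show in the Appendix that for every $\varepsilon>0$,
\begin{equation}\label{W}
\int_M\zeta^{\ell p}Z^p\le\varepsilon N+C_\varepsilon\rho^{-dp}\|u\|_r^p .
\end{equation}
By Leibniz' rule, $|D^k(\chi u)|\le(1-\zeta^{\ell p})|D^ku|+\zeta^{\ell p}CZ$. Convexity and \eqref{W} give
$$
\|D^k(\chi u)\|_p^p\le\|D^ku\|_p^p-\tfrac12N+C\rho^{-dp}\|u\|_r^p .
$$
Likewise $|D^k(\zeta^\ell u)|\le\zeta^\ell(|D^ku|+CZ)$. By H\"older's inequality, \eqref{ell} and \eqref{W},
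$$
1-\|\chi u\|_q^p\le1-\|\chi u\|_q^q\le q\int_M\zeta^{\ell p}|u|^q\le q\,\eta_0^{q-p}\|\zeta^\ell u\|_q^p\le C\eta_0^{q-p}\big(N+\rho^{-dp}\|u\|_r^p\big).
$$
For small $\eta_0$ the term containing $N$ is at most $K^pN/2$, and the lemma follows.
\end{proof}

Let $\sharp$ denote Schwarz symmetrization in the chart. For $v\in C_c^\infty(B_\rho)$ put $w=(-\Delta_g)^mv$, and let $P_\pm=\|w_\pm\|_p$ if $k$ is even, $P_\pm=\|\nabla w_\pm\|_p$ if $k$ is odd. Thus $P_+^p+P_-^p=\|D^kv\|_p^p$.

\begin{lemma}\label{sym}
Let $W(t)=e^{at}(v_+)^\sharp(e^t)$. There is $F\ge0$, supported in $(-\infty,\log\rho]$ and with $\|F\|_p\le P_+$, such that for all $H\ge0$,
\begin{equation}\label{symA}
\langle H,W\rangle\le\langle H,SF\rangle+CC_0\sum_{j\ \mathrm{odd}}\int_{-\infty}^{\log\rho}e^{2t}U_jV_j\,dt .
\end{equation}
If $k\ge2$, then also $X(\log\rho)\le CP_-$.
\end{lemma}
This too is proved in the Appendix. It implies $\|v_+\|_q\le C\|F\|_p$ and, applied to $-v$, also $\|v_-\|_q\le CP_-$.

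\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}
Define
$$
\omega(\e)=\begin{cases}\e^2&\text{if }\tau>2,\\ \e^2|\log\e|^{p+1}&\text{if }\tau=ap'=2,\\ 0&\text{otherwise}.\end{cases}
$$
If $C_0=0$ in \eqref{iso}, we set $\omega=0$ in all cases.

\begin{lemma}\label{loc}
Let $u_i$, $x_i$, $\e_i$ be as in Lemma \ref{conc}. There exist $\rho_0,c,C>0$ such that, for every sequence $\rho_i\le\rho_0$ with $\rho_i/\e_i\to\infty$ and all large $i$,
\begin{equation}\label{key}
J(u_i)\le C\omega(\e_i)-c\Big(\frac{\e_i}{\rho_i}\Big)^\tau+C\rho_i^{-dp}\|u_i\|_r^p .
\end{equation}
\end{lemma}

\begin{proof}
We drop the index $i$. Centre $B_\rho$ at $x_i$ and put $v=\chi u$. By Lemmas \ref{conc} and \ref{cut}, it suffices to bound $J(v)$ by the first two terms in \eqref{key}. Since $\e/\rho\to0$, we may assume $J(v)\ge-\eta_1$, where $\eta_1>0$ is small and fixed.

\emph{Step 1: reduction to the line.} We have $\|v_+\|_q\to1$ and $\|v_-\|_q\to0$. Hence
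$$
\|v\|_q^p\le\|v_+\|_q^p+C\|v_-\|_q^q\le\|v_+\|_q^p+\tfrac12K^pP_-^p .
$$
Take $F$ and $W$ from Lemma \ref{sym} and let $P=\|F\|_p$. Then
\begin{equation}\label{s1}
J(v)\le\|v_+\|_q^p-K^pP^p-\tfrac12K^pP_-^p,
\end{equation}
and $c\le K^pP^p\le1+\eta_1$. Replace $F$ by $F/P$, and put $H=(W/\|W\|_q)^{q-1}$ and $\delta=K-\langle H,SF\rangle$.

Translate $t$ so that $t=0$ corresponds to the radius $e^T\e$, where the constant $T$ is chosen below. The radius $\rho$ then corresponds to $L=\log(\rho/\e)-T$, and $L\to\infty$. By \eqref{symA},
\begin{equation}\label{s2}
\|v_+\|_q\le P(K-\delta+CC_0\rho^2\Gamma),\qquad \Gamma=\sum_{j\ \mathrm{odd}}\int_{-\infty}^Le^{2(t-L)}U_jV_j\,dt\le C .
\end{equation}
It follows that $\delta\le C(\eta_1+\rho_0^2)+o(1)$. With $\Lambda=\delta+P_-^p$, \eqref{s1} and \eqref{s2} give
\begin{equation}\label{s3}
J(v)\le CC_0\rho^2\Gamma-c\Lambda .
\end{equation}

\emph{Step 2: a lower bound for $\Lambda$.} Symmetrization is a contraction in $L^q$. So $H$ converges in $L^{q'}$, and $S^*H$ converges in $L^{p'}$, to the translates by $T$ of functions that depend only on $u_*$. Choose $T$ so large that both have small norm outside $I=[-2T,0]$. From
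$$
K-\delta=\langle S^*H,F\rangle\le K\|F\|_{L^p(I)}+\|S^*H\|_{L^{p'}(\R\setminus I)}
$$
we see that $F$ also has small norm outside $I$, if $\eta_1$ and $\rho_0$ are small. Thus Lemma \ref{main} applies. Moreover $\int_IH\ge c$. We also have $\int_IF\ge c$, because $\int_IF\,S^*H\ge c$ and $S^*H$ is bounded.

It follows that $V_1(t)\ge ce^{-at}$ for $t\ge0$, and so $S^*H(t)\ge ce^{-at}$ for $t\ge k$. Since $F$ vanishes beyond $L$,
$$
(K-\delta)^{p'}\le\|S^*H\|_{L^{p'}(-\infty,L)}^{p'}\le K^{p'}-ce^{-ap'L}.
$$
Hence $\delta\ge ce^{-ap'L}$. If $k\ge2$, Lemma \ref{sym} gives $CP_-\ge X(L)\ge ce^{-bL}$. Therefore
\begin{equation}\label{s4}
\Lambda\ge ce^{-\tau L},\qquad\text{and}\qquad\Lambda\ge cX(L)^p\ \text{ if }k\ge2 .
\end{equation}

\emph{Step 3: an upper bound for $\Gamma$.} Split $(0,L)$ into unit intervals. Lemma \ref{main} gives
\begin{equation}\label{s5}
\Gamma\le Ce^{-2L}+C\sum_{0\le l\le L}e^{2(l-L)}\Phi_l\Psi_l,
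\end{equation}
where $l$ runs over the integers, $\Phi_l=\delta^{1/p}+\phi(l)$ and $\Psi_l=\delta^{1/p'}+e^{-\nu l/p'}$. The inequality $\Phi_l\Psi_l\le\Phi_l^p+\Psi_l^{p'}\le C(\delta+\phi(l)^p)$ yields
$$
\Gamma\le C\delta+\begin{cases}Ce^{-2L}&\text{if }\tau>2,\\ CL^{p+1}e^{-2L}&\text{if }\tau=ap'=2,\\ Ce^{-\tau L}&\text{if }\tau<2\text{ and }ap'\ne bp.\end{cases}
$$
Two cases remain.

Suppose $ap'=bp<2$, so that $k\ge2$. We have $X(t)\le e^{b(L-t)}X(L)$. By \eqref{mU}, we may replace $\Phi_l$ in \eqref{s5} by $e^{b(L-l)}X(L)+\delta^{1/p}+e^{-\nu l/p}$. Since $bp<2$, this gives $\Gamma\le C(\delta+e^{-\tau L}+X(L)^p)$.

Suppose $bp=2<ap'$. Then $\nu>2$ and $\phi(l)=e^{-2l/p}$. Expanding $\Phi_l\Psi_l$ and summing its four terms gives
$$
\Gamma\le C\big(\delta+\delta^{1/p}e^{-2L/p'}+\delta^{1/p'}e^{-2L/p}+e^{-2L}\big)\le C(\delta+e^{-2L}).
$$

In view of \eqref{s4}, in every case $C_0\rho^2\Gamma\le C\rho_0^2\Lambda+C\omega(\e)$. For small $\rho_0$, \eqref{s3} and \eqref{s4} prove the lemma.
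\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}, parts a) and c)]
If \eqref{IJ} fails, there are smooth $u_i$ with $\|u_i\|_q=1$ and $J(u_i)>i\|u_i\|_r^\theta$. Then $\|u_i\|_r\to0$, and Lemmas \ref{conc} and \ref{loc} apply. Taking $\rho_i=\rho_0$ and using $\theta\le p$, we get for large $i$
\begin{equation}\label{contra}
i\|u_i\|_r^\theta\le C\omega(\e_i).
\end{equation}
This is impossible if $\omega=0$. That proves c), and it proves a) unless $\tau>2$ or $\tau=ap'=2$. Assume one of these two conditions.

If $dp<2$, then \eqref{core} contradicts \eqref{contra}. The same happens if $\tau>2$ and $dp\le\tau$, since then $\theta\le\theta_*\le2/d$.

In the remaining cases $\sigma=\tau$. With the constants of \eqref{key}, define $\rho_i$ by $c(\e_i/\rho_i)^\tau=2C\omega(\e_i)$. Then $\rho_i\to0$ and $\rho_i/\e_i\to\infty$. Since $J(u_i)>0$, \eqref{key} gives
$$
\|u_i\|_r^p\ge\omega(\e_i)\rho_i^{dp}.
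$$
If $\tau>2$, the right side is a constant times $\e_i^{2+dp(1-2/\tau)}=\e_i^{2p/\theta_*}$. This contradicts \eqref{contra} for $\theta\le\theta_*$. If $\tau=2$, the right side is a constant times $\e_i^2$ times a power of $|\log\e_i|$. This contradicts \eqref{contra} for $\theta<p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}, part b)]
Here $\tau\ge2$. We use the chart around a point with $\Sc(x_0)>0$.

Let $u_*$ be a radial extremal with $\|D_0^ku_*\|_p=1$, and let $U_j$ be the associated functions on $\R$. Put $F=U_k\ge0$ and $H=(U_0/K)^{q-1}$. Then $\langle H,SF\rangle=K$, and equality in H\"older's inequality gives $V_k=KF^{p-1}$. All the $U_j$ and $V_j$ are therefore bounded and continuous. They are positive, because $H>0$ near $-\infty$ and hence $V_1>0$. After a dilation, Lemma \ref{main} applies with $\delta=0$. It gives
\begin{equation}\label{dec}
\sum_{j=0}^kU_j(t)\le C\phi(t),\qquad\sum_{j=1}^kV_j(t)\le C\phi(t)^{p-1}\qquad(t\ge0).
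\end{equation}

Let $L\ge1$, and let $\rho=2\e e^L$ be small. Fix $\psi\in C_c^\infty(B_1)$ with $0\le\psi\le1$ and $\psi=1$ on $B_{1/2}$. Put
$$
u(x)=\psi(x/\rho)\,\e^{-a}u_*(x/\e),\qquad t=\log(|x|/\e),\qquad \mathcal W=|x|^{-n/p}\sum_{j=0}^kU_j(t).
$$
Then $|\nabla^ju|\le C|x|^{k-j}\mathcal W$ for $j\le k$. By \eqref{dec},
\begin{equation}\label{t-out}
\int_{|x|>\rho/2}|D^ku|^p\le C\phi(L)^p,\qquad K^p\ge\|u\|_q^p\ge K^p-C\phi(L)^p .
\end{equation}

On $\{|x|<\rho/2\}$ the function $u$ is radial. Let $Q=\partial_i(h^{ij}\partial_j)$, and let $A_1$ be the part of $(-\Delta_g)^mu$ that is linear in $h$:
$$
A_1=\sum_{i=0}^{m-1}(-\Delta)^{m-1-i}(-Q)(-\Delta)^iu .
$$
Put $A=A_1$ if $k$ is even, and $A=-\partial_sA_1+\frac12h^{ij}x_ix_j|x|^{-2}u^{[k]}$ if $k$ is odd. The terms of $D^ku$ that are linear in $h$ are $O(|x|^2\mathcal W)$, and those of higher order are $O(|x|^3\mathcal W)$. Taylor's formula for $|\cdot|^p$ gives
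\begin{equation}\label{tay}
|D^ku|^p\le(u^{[k]})^p+p(u^{[k]})^{p-1}A+C|x|^{2+\gamma}\mathcal W^p,\qquad\gamma=\min\{1,2p-2\}.
\end{equation}

Let $R_0=\Sc(x_0)/(n(n+2))>0$. By \eqref{h} and the divergence theorem, the spherical mean of $-Qu^{[j-1]}$, for odd $j$, is $-R_0s^{1-n}(s^{n+1}u^{[j]})'$. Spherical means commute with $\Delta$ and $\partial_s$. So the mean of $A$ is
$$
-R_0\e^2|x|^{-n/p}\sum_{j\ \mathrm{odd}}c_j\,S_k^{-1}\cdots S_{j+1}^{-1}(e^{2t}U_j),
$$
where $c_j=1$ for $j<k$ and $c_k=1/2$.

Multiply this by $(u^{[k]})^{p-1}=K^{-1}|x|^{-n/p'}V_k$ and integrate by parts on $t<L$. The $j$-th term becomes a negative multiple of $\e^2\int_{-\infty}^Le^{2t}U_jV_j\,dt$. The boundary terms vanish at $-\infty$, and at $L$ they are $O(\rho^2\phi(L)^p)$ by \eqref{dec}. The integral of the last term in \eqref{tay} is $O(\e^2\rho^\gamma)$ if $\tau>2$, and $O(\phi(L)^p)$ if $\tau=2$. Keeping only $j=1$ and using \eqref{t-out}, we obtain for small $\rho$
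\begin{equation}\label{low}
J(u)\ge c\,\e^2\int_{-\infty}^Le^{2t}U_1V_1\,dt-C\phi(L)^p .
\end{equation}
On the other hand,
\begin{equation}\label{rn}
\|u\|_r\le C\e^d\Big(1+\int_0^{L+1}e^{drt}\phi(t)^r\,dt\Big)^{1/r}\le C\e^dL^2e^{(d-\tau/p)_+L}.
\end{equation}

Suppose $\sigma>2$. Take $2<\tau'<\tau$ and $e^L=\e^{-2/\tau'}$. As $\e\to0$ we have $\rho\to0$ and $\phi(L)^p=o(\e^2)$, so $J(u)\ge c\e^2$. The power of $\e$ in \eqref{rn} is $d-\frac2{\tau'}(d-\frac\tau p)_+$, which tends to $2/\theta_*$ as $\tau'\to\tau$. Given $\theta>\theta_*$, we can therefore choose $\tau'$ so that $J(u)/\|u\|_r^\theta\to\infty$. Since $\|u\|_q\to K$, \eqref{IJ} fails.

Suppose $\sigma=ap'=2<dp$. Fix $\rho$ and let $\e\to0$. The first bound in \eqref{rn} gives $\|u\|_r\le C\phi(L)$. For large $t$ we have $V_j\ge ce^{-2t/p'}$ for $j\ge1$, hence $F\ge ce^{-2t/p}$ and $U_1\ge ce^{-2t/p}$.

If $bp>2$, then $\phi(L)^p\le C\e^2$, while \eqref{low} gives $J(u)\ge c\e^2L$. If $bp=2$, then $k\ge2$, $p<2$ and $\phi(L)^p\le C\e^2L^p$. In that case the factor $S_{2m}$, whose exponent is $b=2/p$, improves the lower bound to $U_1\ge cte^{-2t/p}$, and so $J(u)\ge c\e^2L^2$. In both cases $J(u)/\|u\|_r^p\to\infty$.
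\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Take $1/r=1/p-(k-1)/n$. Then $d=1$ and $\|u\|_r\le C\|u\|_{W^{k-1,p}}$. Since $\sigma\le p$, we have $\theta_*\ge\min\{p,2\}$. Theorem \ref{t2} a) gives the result unless $\sigma=ap'=2$ and $\min\{p,2\}=p$. This means $p=2$ and $n=2k+2$, where \eqref{IW} with $\theta=2$ is the theorem of \cite{HV,H,C}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Here $dp=kp>2$. The number $ap'-2$ has the sign of $p_+-p$, and $bp-2$ has the sign of $p-p_-$. Thus $\sigma>2$, which is equivalent to $\theta_*<p$, means $p_-<p<p_+$. Similarly $\sigma=ap'=2$ means $p=p_+\ge p_-$. The result follows from Theorem \ref{t2} a) and b).
\end{proof}

\section{Proof of Lemma \ref{main}}\label{smain}
Put
$$
E(t)=\|F\|_{L^p(t,\infty)}^p+\|H\|_{L^{q'}(t,\infty)}^{q'},\qquad Y(t)=\int_{-\infty}^te^{-a(t-t')}H(t')\,dt' .
$$
We have $0\le\delta\le K$, and $E(t)\le\eta$ for $t\ge0$. We shall use the identities
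$$
\frac1p-\frac1q=\frac1{q'}-\frac1{p'}=\frac kn .
$$

We first derive an inequality that takes the place of the Euler--Lagrange system. Fix $t\ge0$ and split $F=F_1+F_2$ and $H=H_1+H_2$, where the index $1$ denotes the restriction to $(-\infty,t)$. The bound $\|S\|\le K$ gives
\begin{align*}
\langle H_1,SF_1\rangle&\le K(1-\|F_2\|_p^p)^{1/p}(1-\|H_2\|_{q'}^{q'})^{1/q'}\le K-cE(t),\\
\langle H_2,SF_2\rangle&\le KE(t)^{1+k/n}\le K\eta^{k/n}E(t).
\end{align*}
By \eqref{ker} and H\"older's inequality,
$$
\langle H_2,SF_1\rangle\le CE(t)^{1/q'}X(t),\qquad\langle H_1,SF_2\rangle\le CE(t)^{1/p}Y(t).
$$
These four terms add up to $K-\delta$. For small $\eta$, Young's inequality yields
\begin{equation}\label{E}
E(t)\le C\big(\delta+X(t)^q+Y(t)^{p'}\big).
\end{equation}
Conversely, $X(0)+Y(0)\le C$. Splitting $(0,t)$ into unit intervals gives
\begin{equation}\label{XY}
\begin{aligned}
X(t)&\le Ce^{-bt}+C\sum_{0\le l\le t}e^{-b(t-l)}E(l)^{1/p},\\
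Y(t)&\le Ce^{-at}+C\sum_{0\le l\le t}e^{-a(t-l)}E(l)^{1/q'}.
\end{aligned}
\end{equation}

As in \cite{G}, smallness now lets us absorb the coupling. Fix $\nu'<\nu$ so close to $\nu$ that
\begin{equation}\label{nu}
\nu'/p>\nu/q,\qquad\nu'/q'>\nu/p'.
\end{equation}
For $t_1>0$ let
$$
\Omega=\sup_{0\le t\le t_1}\frac{E(t)}{\delta+e^{-\nu't}}<\infty .
$$
In \eqref{XY} we use $E^{1/p}\le\eta^{k/n}E^{1/q}$ and $E^{1/q'}\le\eta^{k/n}E^{1/p'}$. Since $\nu'/q<b$ and $\nu'/p'<a$, for $0\le t\le t_1$ we get
$$
X(t)^q+Y(t)^{p'}\le C(1+\eta^{k/n}\Omega)(\delta+e^{-\nu't}).
$$
By \eqref{E}, $\Omega\le C+C\eta^{k/n}\Omega$, with $C$ independent of $t_1$ and $\eta$. Fixing $\eta$ small, we conclude that $E(t)\le C(\delta+e^{-\nu't})$ for all $t\ge0$.

To reach the exact rate, insert this bound in \eqref{XY}. By \eqref{nu} and the inequalities $b\ge\nu/q$ and $a\ge\nu/p'$,
\begin{equation}\label{XY2}
X(t)\le C(\delta^{1/p}+e^{-\nu t/q}),\qquad Y(t)\le C(\delta^{1/q'}+e^{-\nu t/p'}).
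\end{equation}
Since $q>p$ and $p'>q'$, \eqref{E} now gives
\begin{equation}\label{E2}
E(t)\le C(\delta+e^{-\nu t}).
\end{equation}

Insert \eqref{E2} once more in the first line of \eqref{XY}:
$$
X(t)\le C\delta^{1/p}+C\sum_{0\le l\le t}e^{-b(t-l)}e^{-\nu l/p}.
$$
If $bp<ap'$, then $\nu/p>b=\tau/p$. If $bp>ap'$, then $\nu/p=\tau/p<b$. If $bp=ap'$, these three numbers coincide. In each case the sum is at most $C\phi(t)$, which proves \eqref{mX}.

Finally, \eqref{ker} gives $U_j\le C(X+E^{1/p})$ for $j<k$, and $V_j\le C(Y+E^{1/q'})$ for $j\ge1$. Together with \eqref{XY2} and \eqref{E2}, this proves \eqref{mU} and \eqref{mV}. \qed

\section{Appendix}
\begin{proof}[Proof of \eqref{W}]
Interior $L^p$ estimates, interpolation and scaling give, on small concentric coordinate balls and for $j<k$,
$$
s^{j-k}\|\nabla^ju\|_{L^p(B_s)}\le\varepsilon\|D^ku\|_{L^p(B_{2s})}+C_\varepsilon s^{-d}\|u\|_{L^r(B_{2s})}.
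$$
The function $\rho\zeta$ is Lipschitz, uniformly in $\rho$. So there is a Whitney covering of $B_\rho\cap\{\zeta>0\}$ by balls with centres $y_l$ and radii $s_l=c\rho\zeta(y_l)$. The doubled balls lie in $B_{2\rho}$ and have bounded overlap, and $\zeta$ is comparable to $\zeta(y_l)$ on each of them. In particular $\sum_l\zeta(y_l)^n\le C$.

Raise the interior estimate to the power $p$, multiply by $\zeta(y_l)^{\ell p}$ and sum over $l$. The first terms on the right contribute at most $C\varepsilon^pN$. The second terms contribute at most
$$
C_\varepsilon\rho^{-dp}\|u\|_r^p\sum_l\zeta(y_l)^{(\ell-d)p}\le C_\varepsilon\rho^{-dp}\|u\|_r^p,
$$
because $\ell-d=n$. This proves \eqref{W}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sym}]
Let $z\in C_c^\infty(B_\rho)$, and write $\mu(\lambda)=|\{z>\lambda\}|=|B_s|$ for $\lambda>0$. At regular values $\lambda$, the coarea formula, H\"older's inequality and \eqref{iso} give
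\begin{align*}
\big(|\partial B_s|/\beta(s)\big)^2&\le-\mu'(\lambda)\int_{\{z>\lambda\}}(-\Delta_gz)\le-\mu'(\lambda)\int_{B_s}\big((-\Delta_gz)_+\big)^\sharp,\\
\big(|\partial B_s|/\beta(s)\big)^p&\le(-\mu'(\lambda))^{p-1}\int_{\{z=\lambda\}}|\nabla z|^{p-1}.
\end{align*}
Integrating in $\lambda$ as in \cite{T}, we find that the Lipschitz function $(z_+)^\sharp$ satisfies
\begin{gather}
(z_+)^\sharp(s)\le\int_s^\rho\beta(s_1)^2s_1^{1-n}\int_0^{s_1}\big((-\Delta_gz)_+\big)^\sharp(s_2)\,s_2^{n-1}\,ds_2\,ds_1,\label{tal}\\
\big\|\beta^{-1}((z_+)^\sharp)'\big\|_{L^p(\R^n)}\le\|\nabla z_+\|_p .\label{ps}
\end{gather}

Put $f=(w_+)^\sharp$ if $k$ is even, and $f=-\beta^{-1}((w_+)^\sharp)'$ if $k$ is odd. Let $F(t)=e^{(a+k)t}f(e^t)$. Then $F$ has the required support, and $\|F\|_p\le P_+$, by \eqref{ps} in the odd case.

Apply \eqref{tal} to $z=(-\Delta_g)^jv$ for $0\le j<m$. This bounds $W$ by $S_1\cdots S_kF$, modified so that each $S_j$ with $j$ odd acts after multiplication by $\beta(e^{t_j})^21_{t_j<\log\rho}$. Here $t_j$ is the integration variable of $S_j$. The product of these weights is at most
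$$
1+CC_0\sum_{j\ \mathrm{odd}}e^{2t_j}1_{t_j<\log\rho}.
$$
All kernels are nonnegative, so pairing with $H$ gives \eqref{symA}.

If $k\ge2$, then $w$ is the Laplacian of a function supported in $B_\rho$, so $\int w=0$. H\"older's inequality, combined with Poincar\'e's inequality when $k$ is odd, gives
$$
\int w_+=\int w_-\le C\rho^bP_- .
$$
On the other hand $\int w_+=\int(w_+)^\sharp\ge c\int e^{bt}F\,dt=c\rho^bX(\log\rho)$. For odd $k$ this uses one integration by parts and $\beta\ge1$. The lemma follows.
\end{proof}

\end{document}
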